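# High Frequency Bounds and Local Energy Decay for Maxwell's Equations in Exterior Domains with Arbitrary Trapping

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Burq's exponential resolvent bound and logarithmic local energy decay for Maxwell's equations outside any $C^{1,\alpha}$ obstacle, with mixed boundary conditions and piecewise Lipschitz isotropic media. For anisotropic media we show that this theorem is false, even for smooth coefficients and without an obstacle. In that case the worst possible growth of the resolvent is $\exp(|\omega|^{2+o(1)})$.

**Contents.** 1. Introduction · 2. Preliminaries · 3. Quasi-Static Estimates · 4. Low Frequencies $\omega\to0$ · 5. High Frequencies $|\omega|\to\infty$ · 6. Long Time Asymptotics $t\to\infty$ · References · Appendix A. Proof of Theorem 5.5 (ii)

## 1. Introduction

An electromagnetic field $u=(E,H)$ in an exterior domain $\Omega\subset\mathbb R^3$, filled with a lossless medium of permittivity $\varepsilon$ and permeability $\mu$, obeys
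$$\varepsilon\,\partial_tE=\operatorname{rot}H,\qquad \mu\,\partial_tH=-\operatorname{rot}E\qquad\text{in }\Omega. \tag{1.1}$$
On two complementary parts of $\Gamma=\partial\Omega$ we require
$$n\times E=0\ \text{ on }\Gamma_1,\qquad n\times H=0\ \text{ on }\Gamma_2. \tag{1.2}$$
We abbreviate this system by $\partial_tu=-i\mathcal Mu$. The total energy is conserved, and so is the static part $\Pi u$, where $\Pi$ is the orthogonal projection onto the kernel of $\mathcal M$. We ask how fast the remaining part leaves a bounded region if nothing is assumed about trapped rays. This is governed by the operator $\mathcal L_\omega$ which maps $f$ to the radiating solution of $(\mathcal M-\omega)u=f$.

For the scalar wave equation the answer is classical. Ralston [20] showed that trapping rules out decay which is uniform in the energy norm. Burq [6] proved that outside every smooth obstacle the cut-off resolvent is $O(e^{c|\omega|})$, and that smoother data decay logarithmically. Bellassoued [4] extended this to transparent obstacles. These proofs rest on Carleman estimates at boundaries and interfaces; see [5, 8] for later developments.

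For Maxwell's equations much more is known at bounded than at high frequencies. For solution theory and low frequency behaviour we refer to Picard, Weck, and Witsch [18], Osterbrink and Pauly [16], and Strohmaier and Waters [23]. Unique continuation in anisotropic media at a fixed frequency is treated in [9, 14, 2], and logarithmic stabilization in bounded domains in [17]. At high frequencies, Chaumont-Frelet, Moiola, and Spence [7] bounded $\mathcal L_\omega$ for radially monotone media. Very recently Oltman, Spence, Wunsch, and Zou [15] obtained the sharp bound for smooth nontrapping perfect conductors in vacuum, and Waters [25] analysed the resonances of a transparent ball. According to [15, Remark 1.3], no earlier frequency-explicit bound was available for a perfect conductor other than a ball. We know of no such bound that allows arbitrary trapping.

Here we determine the worst case. Let the boundary and the material interfaces be of class $C^{1,\alpha}$, and let the coefficients be piecewise Lipschitz. Data are supported, and solutions are measured, in a fixed ball of radius $R$. If $\mu$ is a scalar multiple of $\varepsilon$ at every point, as in every isotropic medium, then for large $|\omega|$ and $t$ and every $s>0$
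$$\|\mathcal L_\omega\|_R\le e^{c|\omega|},\qquad \|u(t)-\Pi u(0)\|_R\le \frac{c}{(\log t)^{s}}\,\big\|(1+|\mathcal M|)^su(0)\big\| . \tag{1.3}$$
For general anisotropic media the same holds with $\exp(c\,\omega^2\log|\omega|)$ and the rate $(\log\log t/\log t)^{s/2}$. The change of exponent is real: we construct $C^\infty$ coefficients on $\mathbb R^3$, equal to the identity outside a ball, with
$$\|\mathcal L_{\omega_n}\|_R\ge\exp\big(\omega_n^2/\log^{11}\omega_n\big),\qquad\omega_n\to\infty. \tag{1.4}$$

Compared with the scalar case, three difficulties arise:

- The kernel of $\mathcal M$ is infinite dimensional and depends on the topology of $(\Omega,\Gamma_1)$.
- Fields need not be in $H^1$ up to the boundary, so boundary Carleman estimates do not apply to them.
- In anisotropic media two evanescent polarizations can coalesce.

For the first two we use the idea of Osterbrink and Pauly [16]. They obtain uniform estimates from local compactness and uniqueness for a static limit problem, where uniqueness is enforced by compactly supported substitutes for the Dirichlet-Neumann fields. Our starting point is that every frequency is low on scales far below the wavelength. In Section 3 we prove two static estimates for layers of such a width. They contain everything the high frequency argument needs about boundary and transmission conditions. In Section 4 we carry the argument of [16] to the lower half plane. Solutions grow exponentially there, so they can be tested against the compactly supported substitutes but not against the Dirichlet-Neumann fields themselves.

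In Section 5 we connect the layers by a monotonicity lemma. It combines logarithmic convexity in the spirit of Agmon and Nirenberg [1] with the familiar quaternionic form of Maxwell's equations. We then follow Burq's treatment of the far field [6] and leave the real axis by an identity of Vodev [24]. Section 6 contains the main theorem. The example (1.4) is built in the Appendix. It applies the mode exchange technique of Pliś [19] to evanescent waves near exceptional points of a biaxial medium. Such points are known in optics [11, 13].

Boundaries with edges, and interfaces which meet each other or the boundary, are not covered. In the anisotropic case we determine the exponent $2$, but not the logarithmic factors.

## 2. Preliminaries

Let $U_r$ and $S_r$ be the open ball and the sphere of radius $r$ about the origin, and let $\Omega_r:=\Omega\cap U_r$. The letter $c$ denotes positive constants independent of the frequency and the fields.

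**General Assumption 2.1.** Let $0<\alpha\le1$.

- $\Omega$ is open and connected, has compact complement, and lies on one side of its boundary $\Gamma$, a possibly empty $C^{1,\alpha}$ surface.
- $\Gamma_1$ and $\Gamma_2=\Gamma\setminus\overline{\Gamma_1}$ form a weak Lipschitz partition [3]. That is, near each point of $\Gamma$ a bi-Lipschitz chart onto $(-1,1)^3$ maps $\Omega$ to a half cube, and maps $\Gamma_1$ to the empty set, to the whole separating face, or to half of it.
- $\Sigma\subset\Omega$ is a compact $C^{1,\alpha}$ surface without boundary, possibly empty or disconnected.
- $\varepsilon$ and $\mu$ are real, symmetric, uniformly positive definite matrix fields. They are Lipschitz on each component of $\Omega\setminus\Sigma$ and equal to the identity outside a ball.

We set $p:=1$ if $\mu=Z^2\varepsilon$ for a scalar function $Z>0$, and $p:=2$ otherwise.

Let $C^\infty_{\Gamma_j}$ consist of the restrictions to $\Omega$ of test functions or fields on $\mathbb R^3$ which vanish near $\overline{\Gamma_j}$. Its closures in the graph norms of $\operatorname{rot}$ and $\operatorname{div}$ are $\mathbf R_{\Gamma_j}$ and $\mathbf D_{\Gamma_j}$. Pairs $(E,H)$ are measured in the $L^2$ inner product with weight $\Lambda=\operatorname{diag}(\varepsilon,\mu)$, and
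$$\mathcal M(E,H):=(i\varepsilon^{-1}\operatorname{rot}H,\,-i\mu^{-1}\operatorname{rot}E),\qquad\mathcal D(\mathcal M):=\mathbf R_{\Gamma_1}\times\mathbf R_{\Gamma_2}.$$
We quote the following from [3] and [16, Section 2, Theorems 3.4 and 3.11].

**Theorem 2.2.** *The operator $\mathcal M$ is self-adjoint. The following statements hold, also with $(\varepsilon,\Gamma_1,\Gamma_2)$ replaced by $(\mu,\Gamma_2,\Gamma_1)$.*

*(i) If $F,f\in L^2(\Omega)$ and $\int F\cdot\nabla\varphi=-\int f\varphi$ for all $\varphi\in C^\infty_{\Gamma_1}$, then $F\in\mathbf D_{\Gamma_2}$ and $\operatorname{div}F=f$.*

*(ii) (Weck's selection theorem) $\mathbf R_{\Gamma_1}\cap\varepsilon^{-1}\mathbf D_{\Gamma_2}$ embeds compactly into $L^2_{\rm loc}(\overline\Omega)$. On bounded weak Lipschitz domains the corresponding embedding into $L^2$ is compact.*

*(iii) There are finitely many compactly supported irrotational fields $B_\ell\in\mathbf R_{\Gamma_1}$ with the following property. If $E\in\mathbf R_{\Gamma_1}\cap\varepsilon^{-1}\mathbf D_{\Gamma_2}$, $\operatorname{rot}E=0$, $\operatorname{div}\varepsilon E=0$, and $\int\varepsilon E\cdot\overline{B_\ell}=0$ for all $\ell$, then $E=0$.*

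Let $\mathcal K$ be the space of compactly supported elements of the kernel $\mathcal N(\mathcal M)$. It contains the pairs $(\nabla\varphi_1,\nabla\varphi_2)$ with $\varphi_j\in C^\infty_{\Gamma_j}$ and the fields from (iii). Hence
$$(E,H)\perp\mathcal K\ \Longrightarrow\ \varepsilon E\in\mathbf D_{\Gamma_2},\quad \mu H\in\mathbf D_{\Gamma_1},\quad \operatorname{div}\varepsilon E=\operatorname{div}\mu H=0, \tag{2.1}$$
$$\mathcal N(\mathcal M)\cap\mathcal K^\perp=\{0\}. \tag{2.2}$$

Under a bi-Lipschitz map $\Phi$ we transform fields and coefficients by
$$F=(D\Phi)^{T}E\circ\Phi,\qquad\gamma=|\det D\Phi|\,(D\Phi)^{-1}(\varepsilon\circ\Phi)(D\Phi)^{-T}. \tag{2.3}$$
This preserves the boundary conditions [3]. The quantities $|F|$, $|\operatorname{rot}F|$, $|\operatorname{div}\gamma F|$ are pointwise comparable to those of $E$. If $\Phi$ preserves orientation, Maxwell's equations and the energy are invariant.

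Each component of $\Gamma$ or $\Sigma$ is the zero set of a regularized signed distance $\psi$, see [10]. This function is $C^1$ near the component, $C^2$ off it, and satisfies
$$1/c\le|\nabla\psi|\le c,\qquad|\nabla^2\psi|\le c|\psi|^{\alpha-1}. \tag{2.4}$$
We scale these functions so that the collars $\{|\psi|\le1\}$ are compact and disjoint. For components of $\Gamma$ we take $\psi>0$ in $\Omega$.

Fix $\hat r$ such that $U_{\hat r}$ contains $\mathbb R^3\setminus\Omega$, the collars, and $\operatorname{supp}(\Lambda-1)$. Let $R\ge4\hat r$ be arbitrary. We regard $L^2_R:=L^2(\Omega_R)$ as a subspace of $L^2(\Omega)$. The symbol $\|\cdot\|_R$ denotes the norm of the restriction to $\Omega_R$, and also the operator norm on $L^2_R$. Let $\eta$ be smooth and real, with $\eta=0$ near $\overline{U_{\hat r}}$ and $\eta=1$ outside $U_{2\hat r}$.

Let $\mathcal M_0$ be the vacuum operator on $\mathbb R^3$. The commutator $W:=[\mathcal M_0,\eta]$ is a compactly supported matrix field. The resolvent of $\mathcal M_0$ is
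$$\mathcal L^0_\omega f=(\mathcal M_0+\omega+\omega^{-1}\nabla\operatorname{div})(\phi_\omega*f),\qquad\phi_\omega(x)=\frac{e^{i\omega|x|}}{4\pi|x|}. \tag{2.5}$$
For compactly supported $f$ this formula is holomorphic in $\omega\in\mathbb C\setminus\{0\}$. Finally, $\mathcal D_{\rm loc}$ consists of all $u$ with $\zeta u\in\mathcal D(\mathcal M)$ for every $\zeta\in C_c^\infty(\mathbb R^3)$.

**Lemma 2.3.** *The operator $\mathcal L_\omega:=(\mathcal M-\omega)^{-1}:L^2_R\to\mathcal D_{\rm loc}$ continues meromorphically from $\operatorname{Im}\omega>0$ to $\mathbb C\setminus\{0\}$. Away from the poles, $u=\mathcal L_\omega f$ satisfies*
$$(\mathcal M-\omega)u=f,\qquad\eta u=\mathcal L^0_\omega(\eta f+Wu), \tag{2.6}$$
*and $\mathcal L_\omega(\mathcal M-\omega)v=v$ for all $v\in\mathcal D(\mathcal M)\cap L^2_R$.*

*Proof.* We adapt the gluing construction of [22]. Let $\mathcal M_c$ be the Maxwell operator on $\Omega_R$ with $\Gamma_1\cup S_R$ in place of $\Gamma_1$. By Weck's theorem its nonzero spectrum is discrete. Choose $\chi_0,\chi_1,\chi_2\in C_c^\infty(U_R)$ with $\chi_0=1$ near $\overline{U_{\hat r}}$ and $\chi_{j+1}=1$ near $\operatorname{supp}\chi_j$. Put
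$$T_\omega:=(1-\chi_0)\mathcal L^0_\omega(1-\chi_1)+\chi_2(\mathcal M_c-\omega)^{-1}\chi_1 .$$
Then $(\mathcal M-\omega)T_\omega=1+K_\omega$, where
$$K_\omega=-[\mathcal M_0,\chi_0]\mathcal L^0_\omega(1-\chi_1)+[\mathcal M_0,\chi_2](\mathcal M_c-\omega)^{-1}\chi_1 .$$
Each commutator acts on a field which solves the homogeneous Helmholtz equation near the support of that commutator. Thus $K_\omega$ is compact on $L^2_R$. Its poles have finite rank, and $\|K_{i\tau}\|_R\le c/\tau$. The meromorphic Fredholm theorem [21, Theorem XIII.13] continues $\mathcal L_\omega=T_\omega(1+K_\omega)^{-1}$. The stated identities hold for $\operatorname{Im}\omega>0$ and persist by continuation. ∎

By (2.6), $\mathcal L_\omega$ has no pole at a point near which $\|\mathcal L_\omega\|_R$ is bounded. For real $\omega$, (2.6) also shows that $\mathcal L_\omega f$ satisfies the Silver-Müller condition.

## 3. Quasi-Static Estimates

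We write $\partial_\varepsilon E:=(\operatorname{rot}E,\operatorname{div}\varepsilon E)$, and $\|\cdot\|_A$ for the $L^2$ norm over a set $A$. Both lemmas below apply equally to $(\mu,\Gamma_2,\Gamma_1)$. The first says that a field cannot hide in a thin boundary layer.

**Lemma 3.1.** *For all small $\delta>0$ and all $E\in\mathbf R_{\Gamma_1}\cap\varepsilon^{-1}\mathbf D_{\Gamma_2}$,*
$$\|E\|_\Omega^2\le c\Big(\|E\|^2_{\{\operatorname{dist}(\cdot,\Gamma)>\delta\}}+\delta^2\|\partial_\varepsilon E\|_\Omega^2\Big).$$

*Proof.* First let $\gamma$ be a bounded, uniformly positive matrix field on $\mathbb R^3$, and let $F,\partial_\gamma F\in L^2(\mathbb R^3)$. Put $G=\gamma F$. Let $L$ be the slab $\{|y_1|<\delta\}$ or its union with $\{|y_2|<\delta\}$, and let $P$ be the Fourier projection onto $|\xi|\le\lambda$. Bernstein's inequality in one variable gives $\|PF\|_L^2\le c\lambda\delta\|F\|^2$. The identity
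$$|\xi|^2\,\hat G\cdot\overline{\hat F}=(\xi\cdot\hat G)\overline{(\xi\cdot\hat F)}+(\xi\times\hat G)\cdot\overline{(\xi\times\hat F)}$$
gives $|\langle G,(1-P)F\rangle|\le c\lambda^{-1}\|F\|\,\|\partial_\gamma F\|$. Therefore
$$\|F\|^2\le c\langle G,F\rangle\le c\Big(\|F\|_{\mathbb R^3\setminus L}+(\lambda\delta)^{1/2}\|F\|+\lambda^{-1}\|\partial_\gamma F\|\Big)\|F\|.$$
Taking for $\lambda\delta$ a small constant, we obtain
$$\|F\|\le c\big(\|F\|_{\mathbb R^3\setminus L}+\delta\|\partial_\gamma F\|\big). \tag{3.1}$$

Now let $\zeta$ be a cut-off function supported in a boundary chart, and transform $\zeta E$ by (2.3) to a half space. If both boundary conditions occur, we also halve the angle around the separating line. This map is bi-Lipschitz and yields a quarter space with one condition on each face.

Let $\varrho$ be the reflection in a face. We extend by $\gamma(\varrho y)=\varrho\gamma(y)\varrho$ and $F(\varrho y)=\mp\varrho F(y)$, with the minus sign for $\Gamma_1$ and the plus sign for $\Gamma_2$. Approximating $F$ and $\gamma F$ by test fields shows that no surface terms arise in $\operatorname{rot}F$ or $\operatorname{div}\gamma F$. So (3.1), with a fixed multiple of $\delta$, gives
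$$\|\zeta E\|\le c\big(\|E\|_{\{\operatorname{dist}(\cdot,\Gamma)>\delta\}}+\delta\|\partial_\varepsilon E\|+\delta\|E\|\big).$$
We sum over a finite partition of unity near $\Gamma$ and absorb the last term. ∎

The second lemma transports information across an interface.

**Lemma 3.2.** *Let $\psi$ belong to a component of $\Sigma$, with either orientation. For every $\theta>0$ there are $c_\theta,\delta_\theta>0$ such that for $\delta\le\delta_\theta$ and $E,\partial_\varepsilon E\in L^2(\Omega)$*
$$\|E\|^2_{\{|\psi|<2\delta\}}\le\theta\|E\|^2_{\{|\psi|<3\delta\}}+c_\theta\Big(\|E\|^2_{\{2\delta<\psi<3\delta\}}+\delta^2\|\partial_\varepsilon E\|^2_{\{|\psi|<3\delta\}}\Big).$$

*Proof.* Use finitely many $C^1$ charts with $y_3=\psi$. The transformed coefficient is uniformly continuous on each side of $\{y_3=0\}$. It suffices to prove the estimate for concentric cubes of half side $2\delta$ and $3\delta$ centred on this plane. Indeed, we can then sum over centres in $\delta\mathbb Z^2\times\{0\}$, and the overlap is bounded.

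Suppose the estimate for cubes fails for some $\theta$. After rescaling we obtain fields $F_n$ and coefficients $\gamma_n$ on $Q=(-3,3)^3$ with
$$\|F_n\|_Q=1,\qquad\|F_n\|^2_{(-2,2)^3}\ge\theta,\qquad\|F_n\|_{Q\cap\{y_3>2\}}+\|\partial_{\gamma_n}F_n\|_Q\to0 .$$
Along a subsequence $F_n\rightharpoonup F$ and $\gamma_n\to\gamma$ uniformly, where $\gamma$ equals a constant matrix $\gamma_\pm$ for $\pm y_3>0$. The limit is static, that is, $\partial_\gamma F=0$.

In the upper half cube $F$ is analytic and vanishes for $y_3>2$, so it vanishes there identically. Hence $\gamma F=\gamma_-F$ in all of $Q$. Then $F$ is analytic in $Q$, and $F=0$. By the div-curl lemma [12], $\gamma_nF_n\cdot\overline{F_n}\to0$ in the sense of distributions. This contradicts the lower bound $\theta$. ∎

## 4. Low Frequencies $\omega\to0$

**Theorem 4.1.** *There is $\omega_0\in(0,1]$ such that $\mathcal L_\omega+\omega^{-1}\Pi:L^2_R\to L^2_R$ is holomorphic near the disc $|\omega|\le2\omega_0$.*

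*Proof.* We claim that $\|\mathcal L_\omega\|_R\le c/|\omega|$ for all small complex $\omega\neq0$ which are not poles. On the closed subspace $\mathcal K_R:=\mathcal N(\mathcal M)\cap L^2_R$ we have $\mathcal L_\omega=-1/\omega$. So if the claim fails, there are $\omega_n\to0$ and $f_n\in L_R^2$ such that $u_n=(E_n,H_n):=\mathcal L_{\omega_n}f_n$ satisfies
$$f_n\perp\mathcal K_R,\qquad\|f_n\|=o(|\omega_n|),\qquad\|u_n\|_R=1 .$$
Although $u_n$ may grow exponentially, we can test its equation with $v\in\mathcal K$. This gives
$$\langle u_n,v\rangle=-\omega_n^{-1}\langle f_n,v\rangle . \tag{4.1}$$

In particular $u_n\perp\mathcal K_R$. Take $v=(\nabla(\zeta\varphi),0)$ with $\zeta\in C_c^\infty(U_R)$ and $\varphi\in C^\infty_{\Gamma_1}$. Theorem 2.2 (i) gives $\varepsilon\zeta E_n\in\mathbf D_{\Gamma_2}$, with divergence $\nabla\zeta\cdot\varepsilon E_n$. Thus $\zeta E_n$ is bounded in $\mathbf R_{\Gamma_1}\cap\varepsilon^{-1}\mathbf D_{\Gamma_2}$, and the analogous statement holds for $\zeta H_n$. By Weck's theorem a subsequence of $(u_n)$ converges in $L^2(\Omega_{3\hat r})$.

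Since $\operatorname{div}(Wu_n)=-\nabla\eta\cdot(\omega_nu_n+f_n)$, formulas (2.5) and (2.6) give
$$\eta u_n=\mathcal L^0_{\omega_n}(\eta f_n)+(\mathcal M_0+\omega_n)\,\phi_{\omega_n}*(Wu_n)-\nabla\phi_{\omega_n}*\big(\nabla\eta\cdot(u_n+\omega_n^{-1}f_n)\big).$$
The first term is $O(\|f_n\|/|\omega_n|)$ in $L^2_{\rm loc}$. The kernels $\phi_{\omega_n}$ and $\nabla\phi_{\omega_n}$ converge in $L^1_{\rm loc}$. Hence $u_n\to u$ in $L^2_{\rm loc}(\overline\Omega)$, where $\|u\|_R=1$ and
$$\eta u=\mathcal M_0\,\phi_0*(Wu)-\nabla\phi_0*(\nabla\eta\cdot u)=O(|x|^{-2})\qquad(|x|\to\infty).$$
So $u\in L^2(\Omega)\cap\mathcal D_{\rm loc}$ and $\mathcal Mu=0$, which means $u\in\mathcal N(\mathcal M)$. By (4.1) also $u\perp\mathcal K$. This contradicts (2.2).

It follows that $\omega\mathcal L_\omega$ is holomorphic near zero. By the spectral theorem its strong limit along the positive imaginary axis is $-\Pi$. ∎

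## 5. High Frequencies $|\omega|\to\infty$

For real $\omega$ we put
$$k:=1+|\omega|,\qquad\kappa:=k^p,\qquad\Theta(\omega):=\begin{cases}k,&p=1,\\ k^2\log(1+k),&p=2.\end{cases}$$
Unless stated otherwise, $\omega$ is real and $|\omega|\ge\omega_0$ in this section.

### 5.1. A Monotonicity Lemma

The following notion turns an inhomogeneous equation into a homogeneous system.

**Definition 5.1.** A *packet* is a sequence $u_j=(E_j,H_j)\in\mathcal D(\mathcal M)\cap\mathcal N(\mathcal M)^\perp$, $j\ge0$, with
$$\mathcal Mu_j=\omega u_j+u_{j+1},\qquad\sum_j\|u_j\|^2=1 .$$
Its density is $e:=\sum_j\Lambda u_j\cdot\overline{u_j}$, and its mass on a set $A$ is $m(A):=\int_Ae$.

By (2.1) we have the pointwise bound
$$\sum_j\big(|\partial_\varepsilon E_j|^2+|\partial_\mu H_j|^2\big)\le ck^2e . \tag{5.1}$$
Interior regularity [26] shows that $(u_j)$ is square summable in $H^1_{\rm loc}(\Omega\setminus\Sigma)$.

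We identify $\mathbb R^3$ with the pure quaternions, so that $ab=a\times b-a\cdot b$. Left multiplication by a pure quaternion is skew on $\mathbb R^4$. For $\gamma\in\{\varepsilon,\mu\}$ let $s_1,s_2,s_3$ be the columns of $\gamma^{1/2}$, and put $\nabla_\gamma:=\sum s_i\partial_i$. Off $\Sigma$ we have
$$\nabla_\gamma(\gamma^{1/2}F)=(\det\gamma)^{1/2}\gamma^{-1/2}\operatorname{rot}F-\operatorname{div}\gamma F+O(|F|).$$

If $p=2$, let $w$ run through the real and imaginary parts of all $\varepsilon^{1/2}E_j$ and $\mu^{1/2}H_j$. We take $\gamma=\varepsilon$ and $\gamma=\mu$ respectively, and $\lambda=0$.

If $p=1$, put $F_j=\varepsilon^{1/2}E_j$, $G_j=\mu^{1/2}H_j=Z\varepsilon^{1/2}H_j$, and $n=Z(\det\varepsilon)^{1/2}$. Then $\nabla_\varepsilon F_j=i\omega nG_j$ and $\nabla_\varepsilon G_j=-i\omega nF_j$, up to errors $O(|u_j|+|u_{j+1}|)$. Let $w$ run through the real and imaginary parts of the Riemann-Silberstein vectors $(F_j\pm iG_j)/\sqrt2$. We take $\gamma=\varepsilon$ and $\lambda=\pm\omega n$.

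In both cases, with $b:=k^{p-1}$ and sums over the family,
$$\nabla_\gamma w=\lambda w+r,\qquad\sum|w|^2=e,\qquad\sum|r|^2\le cb^2e,\qquad|\lambda|+|\nabla\lambda|\le ck . \tag{5.2}$$

We use two kinds of level functions $\psi$ with values in $[-1,1]$:

- the regularized distances from (2.4), for which we put $g(t):=|t|^{\alpha-1}$;
- the functions $\psi=\frac32-|x-x_0|/r_0$ with $\{|x-x_0|\le3r_0\}\subset\Omega\setminus\Sigma$, for which we put $g:=1$.

Constants may depend on $\psi$. Given $\delta>0$, we call $\{j\delta<\psi<(j+1)\delta\}$ the $j$-th slab and denote its mass by $m_j$.

**Lemma 5.2.** *For every $C\ge1$ there is $C'$ with the following property. Let $\delta\le1/\kappa$. Suppose that the slabs $j-1,\dots,l$ lie in $\Omega\cap\{|\psi|\le1\}$ and, if $\psi$ is a regularized distance, do not meet $\{|\psi|<\delta\}$. Then for every packet*
$$m_{j-1}\le Cm_j\quad\Longrightarrow\quad m_{i-1}\le C'm_i\quad(j\le i\le l).$$

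*Proof.* Put $K=4C/\delta$ and $\rho=g+b$. On the interval of levels under consideration,
$$1\le g\le K,\qquad\textstyle\int g\le c,\qquad k\le K,\qquad\rho\le2K,\qquad\rho^2+k\rho\le cgK . \tag{5.3}$$
The last inequality holds because $b^2\le kb=\kappa\le K$.

*The equation on level sets.* Let $\nu=\gamma^{1/2}\nabla\psi$ and $a_i=|\nu|^{-2}\nu\times s_i$, and define
$$X=|\nu|^{-2}\sum(\nu\cdot s_i)\partial_i,\qquad A=\sum a_i\partial_i,\qquad J=-\lambda|\nu|^{-2}\nu,\qquad B=A+J .$$
Then $X\psi=1$ and $\sum a_i\partial_i\psi=0$. Multiplying (5.2) by $|\nu|^{-2}\nu$ gives
$$Xw=Bw+\tilde r,\qquad|\tilde r|\le c|r| .$$
In this proof, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to the measure $do/|\nabla\psi|$ on the closed surface $\{\psi=t\}$, summed over the family. A prime denotes $d/dt$. Put $h(t)=\|w\|^2$, so that $m_i=\int_{i\delta}^{(i+1)\delta}h$.

For any vector field $Y$, the integral of $\operatorname{div}Y$ with respect to this measure is the derivative of the integral of $Y\cdot\nabla\psi$. We apply this three times. First, $Y=|w|^2X$ gives
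$$h'=2\langle Xw,w\rangle+O(gh). \tag{5.4}$$
Second, let $T=\sum q_i\partial_i$, where the $q_i$ are pure, $|q_i|\le c$, $|\nabla q_i|\le cg$, and $\sum q_i\partial_i\psi=0$. For $Y=(Tw\cdot w)X-\big((q_iXw)\cdot w\big)_i$ the second derivatives of $w$ cancel in $\operatorname{div}Y$. This gives
$$\langle Tw,w\rangle'=2\langle Tw,Xw\rangle+O(g\|\nabla w\|\,\|w\|). \tag{5.5}$$
We may take $T=A$. Since $J\perp a_i$, we may also take $T=k^{-1}JA$. Third,
$$|Aw|^2+|Xw|^2=|\nu|^{-2}\sum_{i,i'}(s_i\cdot s_{i'})\,\partial_iw\cdot\partial_{i'}w+\sum_{i,i'}\big((a_i\times a_{i'})\partial_iw\big)\cdot\partial_{i'}w .$$
Up to $O(g|\nabla w||w|)$, the last sum is the divergence of the tangential field $Y_{i'}=\sum_i((a_i\times a_{i'})\partial_iw)\cdot w$. Hence
$$\|\nabla w\|\le c\big(\|Aw\|+\|Xw\|+g\|w\|\big). \tag{5.6}$$
These relations contain only first derivatives of $w$. By density they hold for $w\in H^1$ and almost all $t$, and the differentiated quantities have absolutely continuous representatives.

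*A monotone quantity.* Let $\sigma\ge K$ and $0\le\theta\le1$ be Lipschitz functions of $t$. Put $\beta=\theta/\sigma$ and
$$D=\langle Aw,w\rangle,\qquad Q=\langle Bw,Jw\rangle,\qquad G=D+\sigma h+\beta Q,\qquad z=Bw+\sigma w .$$
As $J$ is skew, $D=\langle Bw,w\rangle$ and $|Q|=|\langle z,Jw\rangle|\le ck\|z\|\|w\|$. By (5.6), $\|\nabla w\|\le c(\|z\|+\sigma\|w\|)$.

Write $Q=-\langle JAw,w\rangle+\|Jw\|^2$ and differentiate as in (5.4) and (5.5). The main term is $-2\langle JBw,Xw\rangle=-2\langle JBw,\tilde r\rangle$. Therefore
$$|Q'|\le ck\rho\,(\|z\|+\sigma\|w\|)\,\|w\| .$$
Using $\langle Aw,Bw\rangle=\|Bw\|^2-Q$, we find
$$G'+2\sigma G=2\|z\|^2+\sigma'h+\big(\beta'-2(1-\theta)\big)Q+2\langle z-Jw,\tilde r\rangle+\beta Q'+O\big(g\|z\|\|w\|+g\sigma h\big).$$
By Young's inequality and (5.3), there is $c_0\ge1$, independent of $\sigma$ and $\theta$, such that
$$G'+2\sigma G\ge\Big(\sigma'-c_0\big[g\sigma+k^2(1-\theta)^2+k^2\beta'^2\big]\Big)h . \tag{5.7}$$

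Given levels $t_*<t^*$, choose $\theta=\min\{1,\,k(t-t_*),\,k(t^*-t)\}$ on $[t_*,t^*]$. Let $\chi$ be the indicator function of $\{\theta<1\}$, so that $\int\chi\le2/k$. For a constant $M\ge6c_0$ define $\sigma$ by
$$\sigma'=2c_0(g\sigma+3k^2\chi),\qquad\sigma(t_*)=MK .$$
Then $\sigma\le cMK$ by Gronwall's lemma, and $\sigma'\le8c_0\sigma^2$. Consequently
$$k^2\beta'^2\le2k^2\chi+2k^2\sigma'^2\sigma^{-4}\le2k^2\chi+16c_0M^{-2}\sigma' .$$
So the right hand side of (5.7) is nonnegative. Since $\beta$ vanishes at both endpoints, we have shown
$$D(t_*)+MKh(t_*)\ge0\quad\Longrightarrow\quad D(t^*)+cMKh(t^*)\ge0 . \tag{5.8}$$

*Conclusion.* By (5.4), $|h'-2D|\le c_1Kh$. Fix $M$ so that also $2M\ge c_1+1$. Choose a level $t_0$ in the first half of slab $j-1$ with $h(t_0)\le2m_{j-1}/\delta$, and a level $t_1$ in slab $j$ with $h(t_1)\ge m_j/\delta$. Then
$$h(t_0)\le2Ch(t_1)\le e^{K(t_1-t_0)}h(t_1).$$
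If $D+MKh<0$ held throughout $[t_0,t_1]$, then $e^{Kt}h$ would be strictly decreasing there, which is impossible. So (5.8) applies with some $t_*\le t_1$. It gives $h'\ge-cKh$ for $t\ge t_1$. Since $K\delta=4C$ and $h(t_1)\ge m_j/\delta$, the lemma follows. ∎

### 5.2. Compactly Supported Fields

**Lemma 5.3.** *Every packet satisfies $m(\{|x|>R\})\ge e^{-c\kappa}$.*

*Proof.* For fixed sets $O,O'$ write $O\rightsquigarrow O'$ if for each $a>0$ there is $a'$ such that $m(O)\ge e^{-a\kappa}$ implies $m(O')\ge e^{-a'\kappa}$, for all frequencies and packets. This relation is transitive and is preserved under finite unions on the left.

Below, $N$ is the least multiple of $4$ with $N\ge M\kappa$, and $\delta=1/N$. The large constant $M$ may depend on $a$. Note that $\delta k\le1/M$.

**Step 1.** *If $\psi$ is spherical or belongs to a component of $\Sigma$, then $\{-\frac12<\psi<\frac14\}\rightsquigarrow\{\frac14<\psi<\frac12\}$.*

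Suppose the first set has mass at least $e^{-a\kappa}$. Let $j$ maximize $e^im_i$ over $-N\le i<N/4$. For large $M$,
$$e^jm_j\ge N^{-1}e^{-N/2-a\kappa}>e^{-3N/4}.$$
As $m_j\le1$, it follows that
$$j>-3N/4,\qquad m_j\ge e^{-N},\qquad m_i\le e^{j-i}m_j\quad(-N\le i\le j).$$
If $\psi$ is spherical or $j\ge2$, Lemma 5.2 gives $m_{N/4}\ge e^{-cN}$, as required.

Otherwise put $S=m_{-2}+m_{-1}+m_0+m_1$. Then $m_{-3}\le cS$ and $S\ge e^{-cN}$, with $c$ independent of $M$. For $j\le-2$ this follows from Lemma 5.2, and for $|j|\le1$ from the choice of $j$. Lemma 3.2, summed over the packet, and (5.1) give
$$S\le(c\theta+c_\theta M^{-2})(m_{-3}+S+m_2)+c_\theta m_2 .$$
Choosing first $\theta$ and then $M$, we obtain $S\le cm_2$. In particular $m_1\le cm_2$ and $m_2\ge e^{-cN}$. Now Lemma 5.2 again gives $m_{N/4}\ge e^{-cN}$.

**Step 2.** *Let $\Omega'$ be $\Omega$ without the collars $\{0<\psi<\frac14\}$ of the components of $\Gamma$. Then $\Omega'\rightsquigarrow\{|x|>R\}$.*

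By Step 1, a ball of radius $2r_0$ is in relation $\rightsquigarrow$ to the concentric ball of radius $5r_0/4$. Chains of such balls relate any compact subset of a component of $\Omega\setminus\Sigma$ to any nonempty open subset of that component. Step 1 also lets us leave the collar of an interface, and cross it in either direction. Since $\Omega$ is connected, finitely many such moves suffice.

**Step 3.** *We have $m(\Omega')\ge e^{-c\kappa}$.*

For large $M$, Lemma 3.1 and (5.1) show that the mass outside the layers $\{0<\psi<2\delta\}$ at $\Gamma$ is bounded below by a positive constant. So either $m(\Omega')\ge1/c$, or for one component of $\Gamma$
$$\sum_{2\le i<N/4}m_i\ge c_*$$
with a constant $c_*>0$. In the latter case put $C=1+2/c_*$, and let $j$ maximize $C^im_i$ over $1\le i<N/4$. If $j=1$, the sum would be at most $1/(C-1)<c_*$. Hence $j\ge2$, $m_{j-1}\le Cm_j$, and $m_j\ge c_*C^{-N}/N$. Lemma 5.2 gives $m_{N/4}\ge e^{-cN}$, and this slab lies in $\Omega'$. ∎

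**Theorem 5.4.** *For all $v\in\mathcal D(\mathcal M)\cap L^2_R$ we have $\|v\|\le e^{c\kappa}\|(\mathcal M-\omega)v\|$.*

*Proof.* Let $\|v\|=1$ and $\epsilon=\|(\mathcal M-\omega)v\|$. We may assume $\epsilon\le\omega_0/4$. Let $u_0$ be the spectral projection of $v$ onto $[\omega-\omega_0/2,\omega+\omega_0/2]$, and put $u_j=(\mathcal M-\omega)^ju_0$. Then
$$\|v-u_0\|\le2\epsilon/\omega_0\le\tfrac12,\qquad\|u_j\|\le2^{1-j}\epsilon\quad(j\ge1).$$
After normalization, $(u_j)$ is a packet whose mass outside $U_R$ is at most $c\epsilon^2$. Lemma 5.3 gives $\epsilon\ge e^{-c\kappa}$. ∎

The exponent $p$ in $\kappa=k^p$ cannot be lowered in either case.

**Theorem 5.5.** *In each of the following settings there are $\omega_n\to\infty$ and fields $v_n\in\mathcal D(\mathcal M)$ of norm one, supported in a fixed ball, with the stated bound.*

*(i) For a suitable smooth perfect conductor in vacuum, $\omega_n/n\to1$ and $\|(\mathcal M-\omega_n)v_n\|\le e^{-\omega_n/c}$ for large $n$.*

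*(ii) For $\Omega=\mathbb R^3$ and suitable $\varepsilon,\mu\in C^\infty$ satisfying Assumption 2.1,*
$$\|(\mathcal M-\omega_n)v_n\|\le\exp\big(-\omega_n^2/\log^{11}\omega_n\big).$$

*Proof.* For (i) we use the classical whispering gallery modes. Let the obstacle be a smoothed spherical shell with a hole at its north pole, so that $U_1\subset\Omega$ and $\{|x|=1,\ |x_3|\le\frac34\}\subset\Gamma=\Gamma_1$. Let $\omega_n$ be the first positive zero of the spherical Bessel function $j_n$, and let $Y_n=(x_1+ix_2)^n/|x|^n$. Then
$$E=j_n(\omega_n|x|)\,x\times\nabla Y_n,\qquad H=(i\omega_n)^{-1}\operatorname{rot}E$$
is an eigenfield of the perfectly conducting unit ball. Its angular factors are $Y_n$ and the surface gradient of $Y_n$. So the fraction of its energy in the cone $|x_3|\ge|x|/2$ is at most $n^c(3/4)^n$. Multiply it by a smooth function of $x_3$ which equals $1$ for $|x_3|\le\frac12$ and $0$ for $|x_3|\ge\frac23$. Extension by zero and normalization give $v_n$.

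Part (ii) is the subject of Appendix A. ∎

### 5.3. Radiating Solutions

**Theorem 5.6.** *The operator $\mathcal L_\omega+\omega^{-1}\Pi:L^2_R\to L^2_R$ is holomorphic in the region $\{\omega\in\mathbb C:\ |\operatorname{Im}\omega|<e^{-c\Theta(\operatorname{Re}\omega)}\}$. Its norm there is at most $e^{c\Theta(\operatorname{Re}\omega)}$.*

*Proof.* First let $\omega$ be real, $|\omega|\ge\omega_0$, and not a pole. Let $u=\mathcal L_\omega f$ with $f\in L^2_R$, and put $A=\{2R<|x|<4R\}$. Cut $u$ off in $A$ and apply Theorem 5.4 with radius $4R$. This gives
$$\|u\|_{2R}^2\le e^{c\kappa}\big(\|f\|^2+\|u\|_A^2\big). \tag{5.9}$$

For $r>R$ the Cartesian components of $u$ are outgoing solutions of the Helmholtz equation. Expanding them in spherical harmonics and using [27, §10.49(iv)], we get
$$\int_{S_r}|u|^2=\sum_{l\ge0}\alpha_lP_l(|\omega|r),\qquad P_l(z)=z^2|h_l^{(1)}(z)|^2=\sum_{j=0}^ls_{l,j}z^{-2j},$$
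where $\alpha_l\ge0$, $s_{l,0}=1$, and
$$\frac{s_{l,j+1}}{s_{l,j}}=\frac{2j+1}{2j+2}\,(l+j+1)(l-j).$$
Poynting's identity and the radiation condition give
$$\sum_l\alpha_l=-2\operatorname{Im}\langle f,u\rangle\le2\|f\|\,\|u\|_R .$$

Let $R|\omega|\le z\le2R|\omega|$, and let $L\ge12R$ be a constant. For $l\le L\kappa$ we have
$$P_l(2z)\le(l+1)(1+cl/k)^{2l}\le e^{c_L\Theta(\omega)} .$$
For $l>L\kappa$ we have $l\ge6z$. Then each term of $P_l(2z)$ with $j<l/2$ is at most half of the next one. Hence the terms with $j\ge l/2$ make up at least half of the sum, and $P_l(2z)\le2^{1-l}P_l(z)$. Integrating in $r$, we obtain
$$\|u\|_A^2\le e^{c_L\Theta(\omega)}\|f\|\,\|u\|_R+2^{2-L\kappa}\|u\|^2_{2R}.$$
For large $L$ the last term can be absorbed in (5.9). Thus $\|\mathcal L_\omega\|_R\le e^{c\Theta(\omega)}$. In particular there are no real poles with $|\omega|\ge\omega_0$.

Now let $\omega'$ be complex with $|\omega'-\omega|\le\omega_0/4$. On $L^2_R$ we have Vodev's identity
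$$\mathcal L_{\omega'}-\mathcal L_\omega=(\omega'-\omega)\mathcal L_{\omega'}(1-\eta^2)\mathcal L_\omega+(\eta-\mathcal L_{\omega'}W)(\mathcal L^0_{\omega'}-\mathcal L^0_\omega)(\eta+W\mathcal L_\omega).$$
In the upper half plane it follows from the resolvent identity, from (2.6), and from $\mathcal L_{\omega'}\eta=(\eta-\mathcal L_{\omega'}W)\mathcal L^0_{\omega'}$. It persists by continuation.

By (2.5) and interior elliptic estimates, the free operator has norm at most $ck^2$ in the disc of radius $\omega_0/2$ about $\omega$. Cauchy's estimate therefore gives, away from poles,
$$\|\mathcal L_{\omega'}\|_R\le\|\mathcal L_\omega\|_R+ck^2|\omega'-\omega|\,(1+\|\mathcal L_{\omega'}\|_R)(1+\|\mathcal L_\omega\|_R).$$
If $|\omega'-\omega|\le e^{-c\Theta(\omega)}$ with $c$ large, we can absorb $\|\mathcal L_{\omega'}\|_R$ on the right. This proves the bound and excludes poles. Theorem 4.1 covers the remaining range $|\operatorname{Re}\omega'|\le\omega_0$. ∎

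## 6. Long Time Asymptotics $t\to\infty$

For $s>0$ we measure the local energy decay by
$$d_s(t):=\sup\Big\{\|(e^{-it\mathcal M}-\Pi)u\|_R:\ u\in L^2_R,\ \|(1+|\mathcal M|)^su\|\le1\Big\}.$$
By Theorem 2.2, $\Pi u=0$ holds precisely if $u$ satisfies the conditions on the right of (2.1) and is orthogonal to finitely many compactly supported fields. The preceding sections combine to the following theorem.

**Theorem 6.1.** *Let Assumption 2.1 hold, and let $s>0$, $t\ge3$, and $\omega\in\mathbb R$ with $|\omega|\ge2$.*

*(i) If $\mu$ is pointwise a scalar multiple of $\varepsilon$, then*
$$\|\mathcal L_\omega\|_R\le e^{c|\omega|},\qquad d_s(t)\le c\,(\log t)^{-s}.$$

*(ii) In general,*
$$\|\mathcal L_\omega\|_R\le e^{c\,\omega^2\log|\omega|},\qquad d_s(t)\le c\Big(\frac{\log\log t}{\log t}\Big)^{s/2}.$$

*(iii) For the conductor of Theorem 5.5 (i) and large $R$, $n$, and $t$, we have $\|\mathcal L_{\omega_n}\|_R\ge e^{\omega_n/c}$ and $d_1(t)\ge1/(c\log t)$.*

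*(iv) For the smooth medium of Theorem 5.5 (ii) and large $R$, the bound (1.4) holds, and along a sequence $t_n\to\infty$*
$$d_1(t_n)\ge(\log t_n)^{-1/2}(\log\log t_n)^{-6}.$$
*In particular, both estimates in (i) fail for this medium.*

*Proof.* The resolvent bounds in (i) and (ii) are contained in Theorem 5.6. Put $T(\omega)=\mathcal L_\omega+\omega^{-1}\Pi$ on $L^2_R$. For $\operatorname{Im}\omega>0$ this is the compression of $(\mathcal M-\omega)^{-1}(1-\Pi)$, and it is holomorphic across the whole real axis.

Let $\chi\in C_c^\infty((-2,2);[0,1])$ equal $1$ on $[-1,1]$, and let $L\ge1$. By Stone's formula, the compression of $e^{-it\mathcal M}\chi(\mathcal M/L)(1-\Pi)$ to $L^2_R$ is
$$\frac1{2\pi i}\int_{\mathbb R}e^{-it\lambda}\chi(\lambda/L)\big(T(\lambda)-T(\lambda)^*\big)\,d\lambda .$$
Theorem 5.6 and Cauchy's estimate give $\|T(\lambda)\|_R+\|T'(\lambda)\|_R\le e^{c\Theta(\lambda)}$. We integrate by parts once, and we estimate the part $1-\chi(\mathcal M/L)$ by the spectral theorem. This yields
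$$d_s(t)\le t^{-1}e^{c\Theta(L)}+L^{-s}.$$
For large $t$ choose $L$ with $c\Theta(L)=\frac12\log t$. This proves (i) and (ii).

Now let $\epsilon_n\le\frac14$ be the upper bound for $\|(\mathcal M-\omega_n)v_n\|$ in Theorem 5.5, with $\omega_n\ge1$. Lemma 2.3 gives $\|\mathcal L_{\omega_n}\|_R\ge1/\epsilon_n$. Moreover
$$\|\Pi v_n\|\le\epsilon_n/\omega_n,\qquad\|e^{-it\mathcal M}v_n-e^{-it\omega_n}v_n\|\le t\epsilon_n .$$
Hence $d_1(t)\ge1/(2\omega_n+4)$ for $0\le t\le1/(4\epsilon_n)$. For (iii) choose $n$ of order $\log t$. For (iv) take $t_n=1/(4\epsilon_n)$. ∎

## References

1. S. Agmon, L. Nirenberg, *Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space*, Comm. Pure Appl. Math. 20 (1967).
2. J. M. Ball, Y. Capdeboscq, B. Tsering-Xiao, *On uniqueness for time harmonic anisotropic Maxwell's equations with piecewise regular coefficients*, arXiv:1201.2006.
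3. S. Bauer, D. Pauly, M. Schomburg, *The Maxwell compactness property in bounded weak Lipschitz domains with mixed boundary conditions*, SIAM J. Math. Anal. 48 (2016).
4. M. Bellassoued, *Carleman estimates and distribution of resonances for the transparent obstacle and application to the stabilization*, Asymptot. Anal. 35 (2003).
5. M. Bellassoued, J. Le Rousseau, *Carleman estimates for elliptic operators with complex coefficients. Part II: transmission problems*, arXiv:1605.02535.
6. N. Burq, *Décroissance de l'énergie locale de l'équation des ondes pour le problème extérieur et absence de résonance au voisinage du réel*, Acta Math. 180 (1998).
7. T. Chaumont-Frelet, A. Moiola, E. A. Spence, *Explicit bounds for the high-frequency time-harmonic Maxwell equations in heterogeneous media*, arXiv:2301.07092.
8. M. Di Cristo, E. Francini, C.-L. Lin, S. Vessella, J.-N. Wang, *Carleman estimate for second order elliptic equations with Lipschitz leading coefficients and jumps at an interface*, arXiv:1505.06084.
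9. M. Eller, M. Yamamoto, *A Carleman inequality for the stationary anisotropic Maxwell system*, J. Math. Pures Appl. 86 (2006).
10. G. M. Lieberman, *Regularized distance and its applications*, Pacific J. Math. 117 (1985).
11. T. G. Mackay, C. Zhou, A. Lakhtakia, *Dyakonov-Voigt surface waves*, Proc. R. Soc. A 475 (2019).
12. F. Murat, *Compacité par compensation*, Ann. Scuola Norm. Sup. Pisa 5 (1978).
13. E. Narimanov, *Ghost waves in anisotropic materials: negative refractive index and evanescent field enhancement in lossless media*, arXiv:1704.06435.
14. T. Nguyen, J.-N. Wang, *Quantitative uniqueness estimate for the Maxwell system with Lipschitz anisotropic media*, Proc. Amer. Math. Soc. 140 (2012).
15. I. Oltman, E. A. Spence, J. Wunsch, Y. J. Zou, *Maxwell's equations in exterior domains: nontrapping resolvent estimates and analysis of PML truncation*, arXiv:2612.07811.
16. F. Osterbrink, D. Pauly, *Low frequency asymptotics and electro-magneto-statics for time-harmonic Maxwell's equations in exterior weak Lipschitz domains with mixed boundary conditions*, SIAM J. Math. Anal. 52 (2020).
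17. K. D. Phung, *Contrôle et stabilisation d'ondes électromagnétiques*, ESAIM Control Optim. Calc. Var. 5 (2000).
18. R. Picard, N. Weck, K. J. Witsch, *Time-harmonic Maxwell equations in the exterior of perfectly conducting, irregular obstacles*, Analysis 21 (2001).
19. A. Pliś, *A smooth linear elliptic differential equation without any solution in a sphere*, Comm. Pure Appl. Math. 14 (1961).
20. J. Ralston, *Solutions of the wave equation with localized energy*, Comm. Pure Appl. Math. 22 (1969).
21. M. Reed, B. Simon, *Methods of Modern Mathematical Physics IV*, Academic Press, 1978.
22. J. Sjöstrand, M. Zworski, *Complex scaling and the distribution of scattering poles*, J. Amer. Math. Soc. 4 (1991).
23. A. Strohmaier, A. Waters, *Geometric and obstacle scattering at low energy*, Comm. Partial Differential Equations 45 (2020).
24. G. Vodev, *Semi-classical resolvent estimates and regions free of resonances*, Math. Nachr. 287 (2014).
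25. A. Waters, *Spectral theory for transmission problems and resonances for transparent balls*, arXiv:2610.41638.
26. C. Weber, *Regularity theorems for Maxwell's equations*, Math. Methods Appl. Sci. 3 (1981).
27. *NIST Digital Library of Mathematical Functions*, dlmf.nist.gov.

## Appendix A. Proof of Theorem 5.5 (ii)

We first work on $\mathbb T^2\times\mathbb R$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$, with coordinates $(y,s)$ and $\mu=1$. In this appendix $k$ is the frequency itself.

**Proposition A.1.** *For every small $\sigma>0$ and all $k\ge k(\sigma)$ there are a smooth real symmetric matrix field $\varepsilon$ and a smooth real field $E\ne0$ such that $\varepsilon-1$ and $E$ are supported in $|s|\le5$, and*
$$\|\operatorname{rot}\operatorname{rot}E-k^2\varepsilon E\|\le\exp\big(-k^2/\log^{10}k\big)\,\|E\|.$$
*For every $n$ we have $\limsup_{k\to\infty}\|\varepsilon-1\|_{C^n}\le c_n\sigma$, with $c_n$ independent of $\sigma$.*

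The mechanism is as follows. Just beyond an exceptional point, the decay rate of an evanescent mode increases like the square root of the distance. The field can then be handed to a mode with a larger tangential frequency which is closer to its own exceptional point and so, for the moment, decays more slowly. Repeating this raises the decay rate from order $k$ to almost $k^2$. We proceed in four steps:

- **Step 1:** we define a layered medium and study its modes.
- **Step 2:** we choose a chain of modes in which each overtakes its predecessor.
- **Step 3:** we glue the chain, which proves Proposition A.1.
- **Step 4:** we place infinitely many such layers in $\mathbb R^3$.

### Step 1: The layered medium

Let $\varepsilon_*=\operatorname{diag}(1+N(s),1)$ with a real symmetric $2\times2$ matrix $N$. Put $e_\varphi=(\cos\varphi,\sin\varphi)$. For $\xi\in\mathbb Z^2$ with $|\xi|>k$ write
$$\xi=|\xi|e_\varphi,\qquad\tau=|\xi|\cos\vartheta,\qquad k=|\xi|\sin\vartheta,\qquad0<\vartheta<\pi/2 .$$
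Let $\mathbf e$ be the unit vector in the $s$ direction. For functions $a,b$ of $s$ consider
$$E=\Big(a\,e_\varphi-\frac k\tau\,b\,e_{\varphi+\pi/2}\Big)\sin(\xi\cdot y)-\frac{|\xi|}{\tau^2}\,a'\cos(\xi\cdot y)\,\mathbf e . \tag{A.1}$$
Direct computation shows that $\operatorname{rot}\operatorname{rot}E=k^2\varepsilon_*E$ is equivalent to
$$a''=\tau^2a+\tau^2N_{11}a-\tau kN_{12}b,\qquad b''=\tau^2b+\tau kN_{12}a-k^2N_{22}b . \tag{A.2}$$
Here the entries of $N$ refer to the basis $e_\varphi,e_{\varphi+\pi/2}$. From now on constants may depend on $\sigma$. The symbol $o(1)$ refers to $k\to\infty$ and is uniform in all indices.

*The region $|s|\le2$.* Choose $\xi^0\in\mathbb N\times\{0\}$ with $\tau_0=90\sigma k+O(1)$. Fix a smooth, odd, nondecreasing function $g$ with $g=1$ on $[\frac12,\infty)$. Put
$$a_0=b_0=\exp\Big(-\tau_0\int_0^sg\Big),\qquad\nu=\frac{a_0''}{a_0}-\tau_0^2=\tau_0^2(g^2-1)-\tau_0g',$$
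$$N_{11}=0,\qquad N_{12}=-\frac{\nu}{\tau_0k},\qquad N_{22}=-\frac{2\nu}{k^2}.$$
Then (A.2) holds, and we obtain an exact solution $E_0$ on $|s|\le2$. The matrix $N$ is even and vanishes for $\frac12\le|s|\le2$. Its $C^n$ norm is at most $c_n\sigma+o(1)$, with $c_n$ independent of $\sigma$.

*The region $s\ge1$.* Fix $\chi\in C_c^\infty((2,5);[0,1])$ with $\chi=1$ on $[3,4]$. Define $N$ by its quadratic form:
$$N(s)e_\varphi\cdot e_\varphi=\sigma^3\chi(s)\,q(\varphi+\sigma s),\qquad q(\varphi):=\sin\varphi\,\sin(\varphi+\sigma).$$
The two definitions agree on $[1,2]$. Put $\beta(s)=\varphi-\vartheta+\sigma s$. For $f_\pm=a\pm b$, the system (A.2) becomes
$$f_\pm''=Bf_\pm+P_\pm f_\mp, \tag{A.3}$$
where
$$P_+=\tfrac12\sigma^3\chi|\xi|^2q(\beta+2\vartheta),\qquad P_-=\tfrac12\sigma^3\chi|\xi|^2q(\beta),$$
$$B=\tau^2+\tfrac12\sigma^3\chi\Big(\tau^2q(\beta+\vartheta)-k^2q\big(\beta+\vartheta+\tfrac\pi2\big)\Big).$$
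The exceptional point is $\beta=0$.

**Lemma A.2 (Step 1).** *Let $9\sigma k\le\tau\le k^2$, and let $I\subset[1,5]$ be a compact interval on which $0<\beta\le6\sigma$. Solve (A.3) with $f_\pm=1$ and $f_\pm'=-\tau$ at the right endpoint of $I$. Then on $I$ we have $a>0$ and*
$$\tfrac23\tau\le-a'/a\le\tfrac32\tau,\qquad|E|\ge\tfrac23a,\qquad|\nabla^nE|\le k^{c_n}a . \tag{A.4}$$
*Suppose moreover that $P_\pm\ge1$ on $[s,s']\subset I$. Then*
$$k^{-c}e^{-\overline\lambda(s'-s)}\le a(s')/a(s)\le k^ce^{-\underline\lambda(s'-s)}. \tag{A.5}$$
*Here $\underline\lambda^2=\underline B+(\underline P_+\underline P_-)^{1/2}$ is formed with the minima of $B,P_\pm$ over $[s,s']$, and $\overline\lambda$ is formed in the same way with the maxima.*

*Proof.* For small $\sigma$ we have $\vartheta\le\pi/2-8\sigma$ and $\sigma^3|\xi|^2\le\sigma\tau^2$. Hence
$$0\le P_\pm\le\sigma\tau^2,\qquad|B-\tau^2|\le\sigma\tau^2 .$$
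In the direction of decreasing $s$, the vector $(f_+,f_-,-f_+',-f_-')$ solves a linear system with nonnegative coefficients. So its entries stay positive. It follows that $|b|\le a$, $|b'|\le-a'$, and $|a''/a-\tau^2|\le2\sigma\tau^2$.

The function $v=-a'/a$ solves $v'=v^2-a''/a$ and equals $\tau$ at the right endpoint. Thus it cannot leave $[\frac23\tau,\frac32\tau]$ as $s$ decreases. The other bounds in (A.4) follow from (A.1) and (A.2).

For (A.5) put $z=\underline P_-^{1/2}f_++\underline P_+^{1/2}f_-$. By (A.3), $z''\ge\underline\lambda^2z$. Hence $e^{\underline\lambda s}(\underline\lambda z-z')$ is nonincreasing. By positivity and (A.4), $\underline\lambda z-z'$ lies between $k^{-c}a$ and $k^ca$. This gives the upper bound. With the maxima in place of the minima the differential inequality is reversed, which gives the lower bound. ∎

### Step 2: The chain of modes

Let $\delta=(\log k)^{-2}$ and $J=\lfloor k\delta^3\rfloor$. With a constant $c_0>0$ to be chosen below, put for $2\le j\le J$
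$$\hat\tau_j=10\sigma k+(j-2)c_0k\delta,\qquad\ell_j=k\delta^2/\hat\tau_j,\qquad s_2=3,\qquad s_{j+1}=s_j+8\ell_j .$$
Then
$$\hat\tau_j\le ck^2\delta^4,\qquad\frac{\ell_{j+1}}{\ell_j}=1+o(1),\qquad\sum_j\ell_j\le c\,\delta\log k=o(1),\qquad k\delta\ell_j\ge\frac{\log^2k}{c}. \tag{A.6}$$
Also put $\hat\tau_1=30\sigma k$ and $s_1=0$.

For $j\ge1$ let $\xi^j$ be a lattice point nearest to the vector with parameters $\tau=\hat\tau_j$ and $\varphi=\vartheta-\sigma s_j$. Its own parameters satisfy
$$\tau_j=\hat\tau_j+O(1),\qquad\beta_j(s)=\sigma(s-s_j)+O(1/\tau_j),$$
and $1/\tau_j=o(\ell_j)$ for $j\ge2$.

The exchange intervals are
$$I_1=[1,2],\qquad I_j=[s_j+\ell_j,\,s_j+2\ell_j]\subset[3,4]\quad(2\le j\le J).$$
For $1\le j<J$ let $E_j$, with amplitude $a_j$, be the mode of Lemma A.2 for $\xi^j$ on the convex hull of $I_j\cup I_{j+1}$. The bounds (A.4) also hold for $E_0$ on $I_1$.

**Lemma A.3 (Step 2).** *For a suitable $c_0$, all large $k$, $1\le j<J$, and $s<s'$ in $I_j$,*
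$$\frac{a_j(s')}{a_{j-1}(s')}\ge k^{-c}\,e^{c_0k\delta(s'-s)}\,\frac{a_j(s)}{a_{j-1}(s)} .$$

*Proof.* For $j=1,2$ we have $\tau_{j-1}=3\tau_j+O(1)$, and (A.4) suffices.

Let $j\ge3$. On $I_j$,
$$1-o(1)\le\frac{\beta_j}{\sigma\ell_j}\le2+o(1),\qquad9-o(1)\le\frac{\beta_{j-1}}{\sigma\ell_j}\le10+o(1).$$
The angle $\vartheta_j$ is comparable to $k/\tau_j$, so $\ell_j=o(\vartheta_j)$. Also $\vartheta_{j-1}=(1+o(1))\vartheta_j$. For both modes we therefore have on $I_j$
$$q(\beta)=(1+o(1))\,\beta\sin\sigma,\qquad q(\beta+2\vartheta)=(1+o(1))\,q(2\vartheta_j),$$
and $q(2\vartheta_j)$ is comparable to $k/\tau_j$. In particular $P_\pm\ge1$.

As a function of $(\tau,\beta)$, the quantity $\sqrt B$ satisfies $|\partial_\tau\sqrt B|\le2$ and $|\partial_\beta\sqrt B|\le\tau$. So any two of its values on $I_j$, for either mode, differ by at most
$$2c_0k\delta+O(1)+O(\tau_j\ell_j)=(2c_0+o(1))\,k\delta .$$
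Let $\sqrt{B_j}$ be one of these values, and put
$$\Delta_j=\frac{\sigma^3|\xi^j|^2}{4\sqrt{B_j}}\Big(\sigma\ell_j\,\sin\sigma\;q(2\vartheta_j)\Big)^{1/2}.$$
Then $c_1k\delta\le\Delta_j\le ck\delta=o(\tau_j)$, where $c_1>0$ depends only on $\sigma$. Expanding the square roots which define the rates in (A.5), we obtain
$$\underline\lambda_{j-1}-\overline\lambda_j\ge\big(3-\sqrt2-o(1)\big)\Delta_j-(2c_0+o(1))\,k\delta .$$
For $c_0=c_1/2$ this is at least $c_0k\delta$. Now apply (A.5) to both modes. ∎

### Step 3: Gluing

*Proof of Proposition A.1.* Multiply the modes successively by positive constants so that $a_j=a_{j-1}$ at the midpoint of $I_j$, for $1\le j<J$. By Lemma A.3 and (A.6), the ratio $a_j/a_{j-1}$ is at most
$$k^c\exp(-c^{-1}\log^2k)=O(k^{-\infty})$$
on the first quarter of $I_j$. The same bound holds for $a_{j-1}/a_j$ on the last quarter.

Let $\zeta_j(s)$ rise smoothly from $0$ to $1$ inside the first quarter of $I_j$, and return to $0$ inside the last quarter of $I_{j+1}$. Let $\zeta_0=1$ from $s=0$ on, returning to $0$ inside the last quarter of $I_1$. The derivatives of these functions are bounded by powers of $k$. For $s\ge0$ put
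$$E=\sum_{j=0}^{J-1}\zeta_jE_j,\qquad r=\operatorname{rot}\operatorname{rot}E-k^2\varepsilon_*E .$$

The residual $r$ is supported in the quarters just described. Consider such a quarter in $I_j$ with $j<J$, and let $a$ be the larger of the two amplitudes there. Only the smaller mode is being cut off. By (A.4), $|E|\ge a/2$, $|\nabla^nE|\le k^{c_n}a$, and $|\nabla^nr|=O(k^{-\infty})\,a$. On these quarters we define
$$\varepsilon=\varepsilon_*+\frac1{k^2}\left(\frac{r\otimes E+E\otimes r}{|E|^2}-\frac{(r\cdot E)\,E\otimes E}{|E|^4}\right),$$
and elsewhere we put $\varepsilon=\varepsilon_*$. The correction is smooth, real, symmetric, and $O(k^{-\infty})$ in every $C^n$. It satisfies $k^2(\varepsilon-\varepsilon_*)E=r$ on these quarters. Thus $\operatorname{rot}\operatorname{rot}E=k^2\varepsilon E$ holds except on the last quarter of $I_J$.

For $2\le j<J$ the midpoints of $I_j$ and $I_{j+1}$ are at least $7\ell_j$ apart. By (A.4), $a_j$ decreases between them at least by the factor $e^{-4k\delta^2}$. All amplitudes are decreasing and $a_0(0)=1$. So on the last quarter of $I_J$,
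$$a_{J-1}\le\exp\big(-4(J-2)k\delta^2\big)\le\exp(-3k^2\delta^5).$$
The remaining residual is therefore at most $k^c\exp(-3k^2\delta^5)$. On the other hand $a_0\ge e^{-\tau_0s}$, so $\|E\|\ge k^{-c}$.

Finally, extend $E$ and $\varepsilon$ to $s<0$ by reflection in the plane $s=0$. The result is smooth because $a_0$ and $N$ are even. Since $\delta^5=\log^{-10}k$, the proposition follows. ∎

### Step 4: Transfer to $\mathbb R^3$

For $n\ge1$ let $m_n=20\cdot2^n$. Apply Proposition A.1 with parameters $\sigma_n$ and $k_n$, and put
$$(\varepsilon^{(n)},E^{(n)})(y,s)=(\varepsilon,E)\big(m_ny,\ m_n(s-2^{-n})\big),\qquad\omega_n=m_nk_n .$$
Choosing first $\sigma_n$ small and then $k_n$ large, we achieve $\|\varepsilon^{(n)}-1\|_{C^n}\le4^{-n}$ and $\log k_n\ge m_n^2$.

The fields $\varepsilon^{(n)}-1$ and $E^{(n)}$ are supported in the disjoint layers $|s-2^{-n}|\le2^{-n-2}$. Hence
$$\tilde\varepsilon=1+\sum_{n\ge1}(\varepsilon^{(n)}-1)$$
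is smooth and uniformly positive, and it equals $\varepsilon^{(n)}$ on the support of $E^{(n)}$. In the medium $(\tilde\varepsilon,1)$ the pair $v_n=\big(E^{(n)},(i\omega_n)^{-1}\operatorname{rot}E^{(n)}\big)$ satisfies
$$\frac{\|(\mathcal M-\omega_n)v_n\|}{\|v_n\|}\le\frac{2m_n^2}{\omega_n}\exp\Big(-\frac{k_n^2}{\log^{10}k_n}\Big)\le\exp\Big(-\frac{\omega_n^2}{\log^{11}\omega_n}\Big).$$

Embed $\mathbb T^2\times[-1,2]$ smoothly into $\mathbb R^3$ as a thickened torus, preserving orientation. Transport both coefficients and the fields $v_n$ by (2.3). Outside a neighbourhood of the image of $\mathbb T^2\times[0,1]$, join the coefficients to the identity by a smooth convex combination. This changes nothing on the supports of the $v_n$. After normalization we obtain the medium and the fields of Theorem 5.5 (ii). ∎
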